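# Stable naked singularities for a self-gravitating gas with a cold centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spherically symmetric Einstein–Euler equations for a class of gases that includes the Synge gas and every ideal gas with adiabatic index $\gamma>4/3$. Among smooth asymptotically flat data whose temperature vanishes at the centre, we construct an open set that forms naked curvature singularities, with incomplete future null infinity. Such data exist arbitrarily close to Minkowski data. We also give a criterion, with no smallness assumption, for the formation of a locally naked singularity. The proof uses the implosion mechanism that Chen, Shkoller and Vicol found for the Newtonian Euler equations.

## 1. Introduction

### Previous results

The weak cosmic censorship conjecture says that singularities formed from generic regular data cannot be seen from infinity. Following Eardley and Smarr [ES], Christodoulou [C1] proved that spherical dust forms naked singularities in a stable way. Dust has no pressure, and it has remained open whether a fluid with pressure admits naked singularities with any nonlinear stability. The best known results are these.

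- Guo, Hadžić and Jang [GHJ], confirming Ori and Piran [OP], constructed naked singularities from smooth data for $p=\varepsilon\rho$ with $\varepsilon$ small. These relativistic Larson–Penston solutions are exactly self-similar near the singularity.
- Their spherical stability is supported by numerics [HM] and is proved for the Newtonian analogue [GHJS]. Li, Li and Zhu [LLZ] proved instability under non-spherical $C^{1,\alpha}$ perturbations, and point out that the spherical problem is open.
- The examples for a scalar field [C2] and in vacuum [RS] have data of finite regularity. Those of [C2] are stable in a Hölder class matching that regularity [Z, SZ].

To my knowledge, no stability theorem for naked singularities is known for a fluid with pressure. For an ideal gas, even existence has not been proved.

### Results

We use units $G=c=1$. Let $n$ be the rest-mass density, $\mathbf u$ the four-velocity, and $S\ge0$ a function of the specific entropy. With $z=Sn^{\gamma-1}$, the energy density and pressure are
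$$\rho=n(1+I(z)),\qquad p=n\theta(z),\qquad \theta(z)=(\gamma-1)zI'(z).$$
We assume throughout that
$$\gamma>\tfrac43,\qquad 0\le I\in C^\infty([0,\infty)),\qquad I(0)=0,\qquad I'(0)=\tfrac1{\gamma-1}.$$
The ideal gas is $I=z/(\gamma-1)$, and then $z$ is the temperature. The Synge gas has this form with $\gamma=5/3$. The equations are
$$\mathrm{Ric}-\tfrac12\mathrm{R}\,g=8\pi\big((\rho+p)\,\mathbf u\otimes\mathbf u+pg\big),\qquad \nabla\cdot(n\mathbf u)=0,\qquad \mathbf u(S)=0 .$$

We pose spherical data on a slice $\Sigma=\mathbb R^3$ orthogonal to $\mathbf u$. Let $\xi$ be the area radius on $\Sigma$ and put $x=\xi^2$. Write $r$ for the area radius in spacetime and $U=\mathbf u(r)$. The free data are smooth functions $\nu>0$, $\sigma>0$ and $\beta$ of $x$:
$$n=\nu(x),\qquad z=x\sigma(x),\qquad U=\xi\beta(x).\tag{1.1}$$
So the temperature vanishes at the centre and nowhere else. With $m=4\pi\int_0^\xi\rho\,\xi^2d\xi$, the constraints are solved by the metric $(1+U^2-2m/\xi)^{-1}d\xi^2+\xi^2d\Omega^2$ and the second fundamental form with eigenvalues $U_\xi,\,U/\xi,\,U/\xi$.

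Let $\mathcal X$ be the space of asymptotically flat data
$$\nu=(1+x)^{-3}e^{\varphi_1},\qquad \sigma=(1+x)^{-3/2}e^{\varphi_2},\qquad \beta=(1+x)^{-3/2}\varphi_3$$
for which $\|\varphi\|_N=\sum_{j\le N}\sup_{x\ge0}(1+x)^j|\partial_x^j\varphi|$ is finite for every $N$.

We use the definition of incompleteness from [C3] and [RS, Definition 1.1]. Take an asymptotically flat outgoing null cone with affine generator $\mathbf e_+$. Let $\mathbf e_-$ be the ingoing null normal with $g(\mathbf e_+,\mathbf e_-)=-1$. *Future null infinity is incomplete* if the geodesics with initial velocity $\mathbf e_-$ have uniformly bounded affine length as their initial point tends to infinity along the cone.

**Theorem A (stable naked singularities).** *There are an integer $N$, a number $\epsilon_0>0$, and a nonempty set $\mathcal O\subset\mathcal X$, open for $\|\cdot\|_N$, with the following property. For all $(\nu,\sigma,\beta)\in\mathcal O$ and all parameters $\epsilon,G\in(0,\epsilon_0)$, the data $(\epsilon G\nu,\ \epsilon\sigma,\ \sqrt\epsilon\,\beta)$ have a smooth future development $(\mathcal M,g)$ such that:*

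1. *$\mathcal M$ is globally hyperbolic. It is maximal: it has no proper smooth future extension with Cauchy surface $\Sigma$.*
2. *Everywhere $n>0$ and $2m/r\le\frac12$, where $m$ is the Hawking mass. Away from the centre, $p>0$ and the sound speed lies in $(0,1)$.*
3. *The central geodesic has finite length. Along it, $n$ and the scalar curvature are comparable to the remaining proper time raised to the power $-6/(3\gamma-1)$.*
4. *The future boundary of $\mathcal M$ is an outgoing null cone from the singular point to $r=\infty$. The solution extends smoothly across it, except at the vertex.*
5. *Future null infinity is incomplete.*

For fixed $\epsilon,G$ these data form an open subset of $\mathcal X$. As $\epsilon\to0$ they converge to Minkowski data.

For the second theorem, define
$$q=\frac2{3\gamma-1},\qquad Z_0=\frac{\gamma q(1-q)}2,\qquad \Pi(s)=(s-1)(s+2-2q).$$
Let $\lambda=2\kappa$ be the positive root of $\Pi(\lambda)=14Z_0$. For $\gamma=5/3$ this gives $q=\frac12$ and $\lambda=\sqrt{47/12}$. Let $r=\xi a(t,x)$ be the radius, at its own proper time $t$, of the particle that starts at radius $\xi$.

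**Theorem B (large data).** *Let $\nu,\sigma,\beta$ be smooth near $x=0$, with $\nu(0),\sigma(0)>0$ and $\beta(0)\le0$. The Taylor coefficients of the solution at $x=0$ solve closed ODEs, and $a(t,0)$ reaches zero at a finite time $T$. The limit*
$$\Lambda=\lim_{t\uparrow T}(T-t)^\lambda\,\partial_x\log a(t,0)$$
*exists. It depends only on the values and first derivatives of $\nu,\sigma,\beta$ at $0$, and it is an affine, strictly increasing function of $\beta'(0)$.*

*If $\Lambda>0$, there are $x_1,\delta_1>0$ such that the solution is smooth on*
$$\mathcal D_1=\{0\le x\le x_1,\ 0\le t\le T+\delta_1x^{1/\lambda}\}\setminus\{(T,0)\}.$$
*On this set $n\asymp(|T-t|+x^{1/\lambda})^{-3q}$, and an outgoing null geodesic emanates from the singular point $(T,0)$.*

**Scope.** The stability holds within spherical symmetry and subject to one scalar condition, zero central temperature, which the evolution preserves. The theorems do not decide cosmic censorship for data of strictly positive temperature, nor the stability of the solutions in [GHJ].

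### Method

Chen, Shkoller and Vicol [CSV] observed that a cold centre has two effects in the Newtonian Euler equations. The Taylor coefficients at the centre obey closed ODEs, which fix the similarity exponent. Also, all characteristics point outward in similarity variables, so the Taylor remainder is damped in a singularly weighted norm. We use both ideas and their ground-state profile. Its continuation past the collapse time is studied in [E]. We reprove what we need.

Three further observations give the theorems.

- In proper-time comoving coordinates, the Einstein–Euler equations form a local hyperbolic system whose speeds all vanish at $x=0$.
- The domain of determinacy of an arbitrarily small central ball grows exponentially in similarity variables. This removes any need for smallness in Theorem B.
- The collapsing core has radius $(T-t)^{\kappa+q}$ with $\kappa+q>1$. Hence light leaves it faster than it collapses.

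Below, $K$ denotes a large constant and $\delta$ a small positive constant. Both may change from line to line.

## 2. The equations

We keep the parameters $\epsilon=c^{-2}$ and $G$, both in $[0,1]$. Consider
$$g=-\epsilon^{-1}(dt-\epsilon w\,d\xi)^2+A^2d\xi^2+r^2d\Omega^2,\qquad D=\partial_\xi+\epsilon w\,\partial_t .$$
The fluid moves along the lines $\xi=\text{const}$. The quantities $nr^2A$ and $zn^{1-\gamma}$ are independent of $t$. Put
$$\rho=n(1+I(\epsilon z)),\quad p=\frac{n\theta(\epsilon z)}\epsilon,\quad \Gamma=\Big(1+\epsilon U^2-\frac{2\epsilon Gm}r\Big)^{1/2},\quad \mathfrak a=-\frac{Dp}{A(\rho+\epsilon p)} .$$
The Misner–Sharp equations [MS], written in proper time, are
$$\begin{gathered}r_t=U,\qquad U_t=\Gamma\mathfrak a-G\Big(\frac m{r^2}+4\pi\epsilon pr\Big),\qquad \Gamma A_t=DU,\\ m_t=-4\pi\epsilon pr^2U,\qquad w_t=A\mathfrak a .\end{gathered}\tag{2.1}$$
At $t=0$ we impose (1.1) together with $r=\xi$, $w=0$, $A=1/\Gamma$ and $m=4\pi\int_0^\xi\rho\,\xi^2d\xi$.

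For $\epsilon,G>0$, the substitution
$$(t,w,U,m,n,z)\mapsto(t/\sqrt\epsilon,\ \sqrt\epsilon\,w,\ \sqrt\epsilon\,U,\ \epsilon Gm,\ \epsilon Gn,\ \epsilon z)\tag{2.2}$$
preserves $g$ and transforms (2.1) into the system with $\epsilon=G=1$. For $\epsilon=G=0$ we have $p=nz$, and (2.1) is the Newtonian Euler system in Lagrangian form.

**Lemma 1.** *Solutions of this initial value problem satisfy $Dr=\Gamma A$ and $Dm=4\pi\rho r^2\Gamma A$. For $\epsilon=G=1$ they solve the Einstein–Euler equations.*

*Proof.* We have $[\partial_t,D]=\epsilon A\mathfrak a\,\partial_t$. Differentiating $\Gamma^2$ gives $\Gamma_t=\epsilon U\mathfrak a$. The equation of state gives $(\rho r^2A)_t=-\epsilon p(r^2A)_t$. Therefore
$$\partial_t(Dr-\Gamma A)=0,\qquad \partial_t(Dm-4\pi\rho r^2\Gamma A)=-8\pi\epsilon prU\,(Dr-\Gamma A).$$
Both differences vanish initially, so they vanish for all $t$.

Let $\epsilon=G=1$. The orthonormal frame $\mathbf e_0=\mathbf u=\partial_t$, $\mathbf e_1=D/A$ satisfies $\nabla_{\mathbf e_0}\mathbf e_0=\mathfrak a\mathbf e_1$ and $\nabla_{\mathbf e_1}\mathbf e_0=(A_t/A)\mathbf e_1$. So the definition of $\mathfrak a$ and the identity for $(\rho r^2A)_t$ are the Euler equations.

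The $00$, $01$ and $11$ components of the Hessian of $r$ are
$$U_t-\mathfrak a\Gamma=-\frac m{r^2}-4\pi pr,\qquad \Gamma_t-\mathfrak aU=0,\qquad \mathbf e_1\Gamma-\frac{UA_t}A=\frac m{r^2}-4\pi\rho r .$$
The last identity follows by applying $\mathbf e_1$ to $\Gamma^2$. Since $|\nabla r|^2=\Gamma^2-U^2=1-2m/r$, these are the non-angular Einstein equations. The angular equation follows from the Bianchi identity, because $dr\ne0$. ∎

Write $r=\xi a$, $U=\xi b$, $n=\nu e^L$, $m=\xi^3\mu$, $w=\xi\omega$ and $\mathfrak a=\xi f$. Then $W=(a,b,L,\mu,\omega)$, as a function of $(t,x)$, satisfies
$$\begin{gathered}a_t=b,\qquad b_t=\Gamma f-G\Big(\frac\mu{a^2}+4\pi\epsilon pa\Big),\qquad L_t=-\frac{2b}a-\frac{b+\mathfrak Db}{\Gamma A},\\ \mu_t=-4\pi\epsilon pa^2b,\qquad \omega_t=Af .\end{gathered}\tag{2.3}$$
Here $\mathfrak D=2x\partial_x+\epsilon x\omega\,\partial_t$, and with $A_0=A|_{t=0}$,
$$A=A_0a^{-2}e^{-L},\qquad \Gamma^2=1+\epsilon x\Big(b^2-\frac{2G\mu}a\Big),\qquad Af=-P-C^2\mathfrak DL .$$
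To define $P$ and $C$, set $\zeta=\sigma e^{(\gamma-1)L}$, so that $z=x\zeta$. Evaluate $\vartheta(s)=\theta(s)/s$, $\theta'$ and $h=1+I+\theta$ at $\epsilon x\zeta$. Then $p=nx\zeta\vartheta$ and
$$C^2=\frac\zeta h\big(\vartheta+(\gamma-1)\theta'\big),\qquad P=\frac{2\zeta}h\Big(\theta'\Big(1+\frac{x\sigma'}\sigma\Big)+\vartheta\,\frac{x\nu'}\nu\Big).$$
The sound speed is $\xi C$.

Lemma 1 gives $A=a$ at $x=0$. So if $W$ is smooth in $(t,x)$, the fluid and the metric
$$g=-\epsilon^{-1}(dt-\epsilon\omega\,\mathbf y\cdot d\mathbf y)^2+a^2|d\mathbf y|^2+\frac{A^2-a^2}x(\mathbf y\cdot d\mathbf y)^2,\qquad \mathbf y\in\mathbb R^3,\ |\mathbf y|=\xi,$$
are smooth at the centre.

Call a state *admissible* if $a,\Gamma,C>0$ and $|\epsilon x\omega C|<A$. By (2.3), each of
$$a_t,\qquad \mu_t,\qquad \omega_t-\frac A\Gamma b_t,\qquad \Big(\partial_t\pm\frac CA\mathfrak D\Big)b\pm\Gamma C\Big(\partial_t\pm\frac CA\mathfrak D\Big)L$$
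equals a smooth function of $(x,W)$. On admissible states, (2.3) therefore has the form
$$W_t+\mathfrak B(x,W)\,xW_x=\mathfrak F(x,W).\tag{2.4}$$
The eigenvalues of $\mathfrak B$ are $0,0,0$ and $\pm2C/(A\pm\epsilon x\omega C)$. There is a smooth invertible matrix $\mathsf L$ of left eigenvectors, so $H=\mathsf L^{\mathsf T}\mathsf L$ is a symmetrizer. This remains true at $x=0$, where $C^2=\gamma\zeta>0$. No boundary condition is needed there, because all speeds vanish: one may extend the data and coefficients to $x<0$ without affecting $x\ge0$.

A *domain of determinacy* is a region $\{t_1\le t\le t_2,\ x_-(t)\le x\le x_+(t)\}$ whose lateral sides are crossed strictly outward by all characteristics. We also allow $x_-\equiv0$. On such domains we use the standard theory of symmetrizable hyperbolic systems [K, M].

- **(H1)** Smooth data with values in a compact set of admissible states have a unique smooth local solution. Its existence time and bounds depend only on that set and on bounds for the data and coefficients. It continues as long as it stays in a compact admissible set with $W_x$ bounded.
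- **(H2)** Suppose a smooth solution exists on a compact domain of determinacy, and let $j\ge2$. After a smooth perturbation that is small in $H^j$ for the data and in $C^{j+2}$ for the coefficients, the solution exists on the same domain. It is close to the original in $H^j$ on each slice.

Solutions on overlapping domains of determinacy agree by uniqueness, and we patch them without comment.

## 3. Scaling and the profile

We have $0<q<\frac23$ and $Z_0=(2+q)(1-q)/6$. Hence $Z_0<\frac13$ and $14Z_0>\frac{14}3(1-q)$. The last number exceeds both $\Pi(\frac43)=\frac{10-6q}9$ and $\Pi(2-2q)=4(1-2q)(1-q)$. Therefore
$$\kappa>\tfrac23>q,\qquad \kappa+q>1,\qquad \lambda-2\sqrt{Z_0}>\tfrac16 .\tag{3.1}$$
Fix $k$ with $\max(0,1-2q)<k<\kappa-q$.

For $\ell>0$, rescale about $(T,0)$ by
$$\tilde t=\frac{t-T}\ell,\qquad \tilde x=\frac x{\ell^\lambda},\qquad W^\ell=\big(\ell^{-q}a,\ \ell^{1-q}b,\ L+3q\log\ell,\ \mu,\ \ell^k\omega\big).$$
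Using $3q(\gamma-1)=2-2q$, one checks that $W^\ell$ solves (2.3) with four changes:

- the functions $\nu,\sigma,A_0$ become $\nu(\ell^\lambda\,\cdot),\sigma(\ell^\lambda\,\cdot),A_0(\ell^\lambda\,\cdot)$;
- $\epsilon$ becomes $\epsilon\ell^{\lambda-1-k}$ in $\mathfrak D$, and $\epsilon\ell^{\lambda+2q-2}$ elsewhere;
- $G$ becomes $G\ell^{2-3q}$;
- the right side of the $\omega$ equation is multiplied by $\ell^{k+2q-1}$.

All these exponents are positive. Put $\sigma_0=\sigma(0)$. As $\ell\to0$, the coefficients and the symmetrizer converge on compact sets, with derivatives and at rate $O(\ell^\delta)$, to those of
$$a_t=b,\quad b_t=-\frac{2\zeta}A(1+\gamma xL_x),\quad L_t=-\frac{2b}a-\frac{b+2xb_x}A,\quad \mu_t=\omega_t=0 .\tag{3.2}$$
Here $A=a^{-2}e^{-L}$, $\zeta=\sigma_0e^{(\gamma-1)L}$ and $C^2=\gamma\zeta$. The quantity $a+2xa_x-A$ is constant in time. When it vanishes, (3.2) is the Newtonian Euler system.

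Define $\alpha>0$ by $q(1-q)\alpha^{3\gamma-1}=2\sigma_0$, and put $\mu_0=4\pi\nu(0)/3$. The next lemma describes the ground state of [CSV] in these variables.

**Lemma 2.** *For $t<0$, system (3.2) has a solution with $A=a+2xa_x$ of the form*
$$W^{\rm ss}=\big(|t|^q\bar a,\ |t|^{q-1}\bar b,\ \bar L-3q\log|t|,\ \mu_0,\ 0\big),$$
*where $\bar W=(\bar a,\bar b,\bar L,\mu_0,0)$ is a smooth function of $y=x/|t|^\lambda\in[0,\infty)$. It satisfies*
$$\bar a=\alpha\big(1+y+O(y^2)\big),\qquad \bar C/\bar A\le\sqrt{Z_0}.$$
*For some $\delta_0>0$, it extends as a smooth admissible self-similar solution to $\{x>0,\ t\le\delta_0x^{1/\lambda}\}$.*

*Proof.* Put $y=e^{\lambda s}$, and let a prime denote $d/ds$. Set
$$V=\bar a'/\bar a,\qquad E=(\alpha/\bar a)^{2/q},\qquad X=\kappa+V,\qquad Z=Z_0E\,(\kappa/X)^{\gamma-1}.$$
Then $\bar b=(V-q)\bar a$, $\bar A=\bar aX/\kappa$ and $\bar C^2=Z\bar a^2$. The equations are equivalent to
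$$\Big(1-\frac Z{X^2}\Big)V'=(q-V)(1-q+V)-\frac ZX\Big(\frac\lambda\gamma-3V\Big),\qquad E'=-\frac2qVE .\tag{3.3}$$
The point $(V,E)=(0,1)$ is an equilibrium. Its eigenvalues $\chi$ solve
$$(1-Z_0/\kappa^2)\chi^2-(2q-1+5Z_0/\kappa)\chi-2(1-q)=0 .$$
One root is $\lambda$, since $\Pi(\lambda)=14Z_0$. The other is negative. The unstable manifold therefore gives a solution analytic in $y$ near $0$, with $V=\lambda y+O(y^2)$ and $E=1-2y/q+O(y^2)$.

This solution enters the region $\{V>0,\ 0<E<1\}$. There $Z\le Z_0<\kappa^2\le X^2$, so (3.3) is regular and $\bar C/\bar A=\kappa\sqrt Z/X\le\sqrt{Z_0}$. The right side of the first equation equals $q(1-q)(1-E)>0$ at $V=0$, and it is negative for large $V$. Also $E$ decreases. So the solution stays in the region, is bounded, and exists for all $s$.

Suppose $E$ had a positive limit. Then $\int^\infty V\,ds<\infty$, so $V\to0$ because $V'$ is bounded. But then $V'$ would have a positive limit, which is absurd. Hence $E\to0$, and the first equation gives $V\to q$.

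Put $v=V-q$. We have $v'=-v+O(v^2+E)$ and $E'=-(2+2v/q)E$. It follows that $v=O(e^{-s})$ and $E\asymp e^{-2s}$.

On the line $x=1$ we have $t=-e^{-s}$. The functions $J=e^sv$ and $\hat E=e^{2s}E$ are bounded as $t\uparrow0$, and $\hat E$ is bounded away from zero. With $v=-tJ$ and $\hat Z=Z_0\hat E(\kappa/X)^{\gamma-1}$, system (3.3) becomes
$$\Big(1-\frac{t^2\hat Z}{X^2}\Big)J_t=-J^2-\hat Z\Big(\frac v{X^2}+\frac{\lambda/\gamma-3V}X\Big),\qquad \hat E_t=-\frac2qJ\hat E .$$
This system is regular at $t=0$. So $a=\alpha\hat E^{-q/2}$, $b=Ja$ and $A=aX/\kappa$ extend smoothly across $t=0$, with $a,A>0$. Scaling gives the extension for all $x>0$. ∎

## 4. The singularity: proof of Theorem B

We treat all $(\epsilon,G)\in[0,1]^2$ together. The constants in this section are locally uniform in $(\epsilon,G)$ and in the data, measured in $C^N$ near $x=0$. The integer $N$ is fixed in Step 3 below.

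Put $T-t=e^{-\tau}$ and $\hat W(\tau,y)=W^{T-t}(-1,y)$. Then
$$\hat W_\tau+B(\tau,y,\hat W)\,y\hat W_y=F(\tau,y,\hat W).\tag{4.1}$$
Here $B=\lambda+\mathfrak B$ and $F=\mathfrak F+(q\hat a,(q-1)\hat b,-3q,0,-k\hat\omega)$, where $\mathfrak B$ and $\mathfrak F$ belong to the rescaled system. These coefficients converge at rate $O(e^{-\delta\tau})$ to functions of $\hat W$ alone. For each $\Lambda>0$, the function $\bar W(\Lambda y)$ is a stationary solution of the limit equation.

### The Taylor coefficients

The operator $x\partial_x$ preserves the order of vanishing at $x=0$. So (2.4) induces a triangular hierarchy of ODEs for the Taylor coefficients there, and each equation of order $j\ge1$ is linear in its own unknown. We define the coefficients by solving this hierarchy. Write $\hat W_j(\tau)$ for the resulting coefficient of $y^j$ in $\hat W$.

**Lemma 3.** *The time $T$ is finite, the limit $\Lambda$ exists, and both depend continuously on the data and on $(\epsilon,G)$. Each $\hat W_j(\tau)$ converges exponentially to the $j$-th Taylor coefficient of $\bar W(\Lambda y)$. The dependence of $\Lambda$ on the data is as stated in Theorem B.*

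*Proof.* **Order zero.** At $x=0$ we have $A=a$, $L=-3\log a$, $\mu=\mu_0$, and
$$a_{tt}=-2\sigma_0a^{2-3\gamma}-G\mu_0a^{-2},\qquad \omega_t=-2\sigma_0a^{3-3\gamma}.$$
Since $a(0)=1$ and $a_t(0)\le0$, the function $a$ reaches zero at a finite time $T$. Conservation of energy gives
$$a_t^2=\frac{4\sigma_0}{3\gamma-3}\,a^{3-3\gamma}\big(1+O(a^{3\gamma-4})\big).$$
With $\ell=T-t$, integration yields
$$a=\alpha\ell^q(1+O(\ell^\delta)),\qquad b=-q\alpha\ell^{q-1}(1+O(\ell^\delta)),\qquad \omega_t=O(\ell^{2q-2}).$$
Since $k>\max(0,1-2q)$, we obtain $\hat W_0=\bar W(0)+O(e^{-\delta\tau})$.

**The linear operators.** For $j\ge1$,
$$\partial_\tau\hat W_j=\big(\mathsf M_j-j\lambda+O(e^{-\delta\tau})\big)\hat W_j+\Phi_j(\tau,\hat W_0,\dots,\hat W_{j-1}).$$
The functions $\Phi_j$ converge exponentially to the corresponding functions for the limit equation, and $\Phi_1=O(e^{-\delta\tau})$. The constant matrix $\mathsf M_j$ comes from linearizing (3.2) about its homogeneous solution $a=\alpha|t|^q$. An eigenvalue $s$ corresponds to a perturbation
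$$x^j|t|^{-s}\big(c_1|t|^q,\ c_2|t|^{q-1},\ c_3,\ c_4,\ c_5|t|^{-k}\big).$$

The three conserved quantities $\mu$, $\omega$ and $a+2xa_x-A$ give the eigenvalues $0$, $-k$ and $q$. Suppose their perturbations vanish, and let $d(t)x^j$ be the perturbation of $a$. Then $A$ is perturbed by $(1+2j)\,d\,x^j$ and $L$ by $-(3+2j)\,d\,x^j/a$. Hence
$$d_{tt}=2\sigma_0a^{1-3\gamma}\big(3\gamma-2+\gamma j(2j+5)\big)d=\frac{(2-q)(1-q)+2j(2j+5)Z_0}{t^2}\,d .\tag{4.2}$$
Setting $d=|t|^{q-s}$ shows that the other two eigenvalues solve $\Pi(s)=2j(2j+5)Z_0$. One root is negative. The positive root is $\lambda$ when $j=1$. For $j\ge2$ it is less than $j\lambda$, because
$$\Pi(j\lambda)-2j(2j+5)Z_0=(j-1)\big(j(\lambda^2-4Z_0)+2-2q\big)>0 .$$
So all eigenvalues of $\mathsf M_j-j\lambda$ are negative, except for a simple zero when $j=1$. The kernel in that case is spanned by $\partial_y\bar W(0)$.

**Convergence.** The semigroup $e^{\tau(\mathsf M_1-\lambda)}$ is bounded, so $\hat W_1$ is bounded by Grönwall's inequality. Duhamel's formula then shows that $\hat W_1$ converges exponentially to a multiple of $\partial_y\bar W(0)$. Since $\partial_y\log\bar a(0)=1$, the multiple is $\Lambda$.

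By induction, each $\hat W_j$ with $j\ge2$ converges exponentially to the unique solution of its stationary equation. This solution is the Taylor coefficient of $\bar W(\Lambda y)$. All these convergences are locally uniform in the data, which gives continuity.

**Dependence on the data.** The equations of orders zero and one involve only the values and first derivatives of the data at $0$. The number $\beta'(0)$ enters only as the initial value of $b_x(\cdot,0)$. So $\Lambda$ is affine in $\beta'(0)$.

Increase $\beta'(0)$ by one, and let $d$ be the resulting change in $a_x(\cdot,0)$. The quantity $\mu_x(\cdot,0)$ does not change, and by Lemma 1 the quantity $A_x(\cdot,0)$ changes by $3d$. As in (4.2),
$$d_{tt}=\big(2\sigma_0(10\gamma-2)a^{1-3\gamma}+2G\mu_0a^{-3}\big)d,\qquad d(0)=0,\quad d_t(0)=1 .$$
So $d$ is positive and increasing, and the change in $\Lambda$ is nonnegative.

The vector $\ell^{\lambda-q}(d,\ell d_t)$ solves a linear system in $\tau$. Its matrix converges exponentially to one with eigenvalues $0$ and $s_--\lambda$, where $s_-<0$ is the negative root above. If $\Lambda$ did not change, this vector would tend to zero. By Levinson's theorem [CL, Ch. 3, §8] it would then be $O(\ell^{\lambda-s_-})$. That forces $d\to0$, a contradiction. ∎

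### The solution up to and past the collapse time

**Proposition 4.** *If $\Lambda>0$, the solution is smooth on a set $\mathcal D_1$ as in Theorem B. With $\ell=|T-t|+x^{1/\lambda}$, it satisfies*
$$a\asymp A\asymp\ell^q,\quad e^L\asymp\ell^{-3q},\quad |b|\lesssim\ell^{q-1},\quad |\mu|\lesssim1,\quad |\omega|\lesssim\ell^{-k}\tag{4.3}$$
*there. The numbers $x_1,\delta_1$ and the implied constants are locally uniform.*

*Proof.* **Step 1: a thin strip before time $T$.** Fix $t_0<T$ and substitute $x=\eta\hat x$ in (2.4). The coefficients become $\mathfrak B(\eta\hat x,W)$ and $\mathfrak F(\eta\hat x,W)$, and the data become $W(0,\eta\hat x)$.

For $\eta=0$, the central solution solves this problem. For large $K$, the set $\{0\le t\le t_0,\ 0\le\hat x\le e^{-Kt}\}$ is a domain of determinacy for it. Apply (H2) with $\eta$ small. The true solution then exists on $[0,t_0]\times[0,x_0]$ for some $x_0>0$ depending on $t_0$. Its Taylor coefficients are those of Lemma 3.

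**Step 2: choice of a radius $Y$.** By Lemma 2 and scaling, the characteristic speeds of $W^{\rm ss}(t,\Lambda x)$ are $O(x^{1-1/\lambda})$ for $|t|\le1$ and large $x$. So we can fix $Y$ so large that this solution is smooth on
$$\Delta=\Big\{|t|\le1,\ \ \frac Y4+\frac{Y(t+1)}{20}\le x\le Y-\frac{Y(t+1)}{20}\Big\}$$
and has $\Delta$ as a domain of determinacy. Note that $\Delta$ contains $[-1,1]\times\{Y/2\}$.

**Step 3: convergence on $0\le y\le Y$.** Write $\partial=y\partial_y$. For an integer $M\ge1$ to be chosen, put
$$W^{\rm app}=\bar W(\Lambda y)+\sum_{j=0}^M\big(\hat W_j(\tau)-\hat W_j(\infty)\big)y^j .$$
Let $\mathcal R$ be its residual in (4.1). The Taylor coefficients of $\mathcal R$ vanish through order $M$. By Lemma 3, its $y$-derivatives through order $M+3$ are $O(e^{-\delta\tau})$ on $[0,Y]$. Thus
$$|\partial^i\mathcal R|\le C_Me^{-\delta\tau}y^{M+1}\qquad(i\le2).$$

The remainder $R=\hat W-W^{\rm app}$ vanishes to order $M+1$ at $y=0$. It solves
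$$R_\tau+B(\tau,y,\hat W)\,\partial R=\mathsf NR+\mathcal R,$$
where $\mathsf N$ is a smooth matrix function of $(\tau,y,R,W^{\rm app},\partial W^{\rm app})$. We estimate $R$ for $\tau\ge\tau_0$ on the growing interval
$$0\le y\le Y(\tau):=\min\big(Y,\ y_0e^{(\tau-\tau_0)/8}\big),$$
using the energy
$$\mathcal E(\tau)=\sum_{i=0}^2\int_0^{Y(\tau)}\langle H\partial^iR,\partial^iR\rangle\Big(\frac Yy\Big)^{2M}\frac{dy}y .$$
The weight is at least $1$. So the Sobolev inequality in $\log y$, on a half-line, gives $|R|+|\partial R|\lesssim\mathcal E^{1/2}$ with a constant independent of $M$ and $Y(\tau)$. Since $M\ge1$, the energy also bounds $R_y$.

Assume as a bootstrap hypothesis that $\mathcal E\le\eta_0$, with $\eta_0$ small. Take $\tau_0$ large, depending on $M$. By Lemma 2 and (3.1), all eigenvalues of $B$ then exceed $\frac17$, so
$$HB\ge\tfrac17H .\tag{4.4}$$
Since $\frac17>\frac18$, the region $y\le Y(\tau)$ is a domain of determinacy.

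Commute the equation with $\partial^i$ for $i\le2$, and integrate by parts. There are four contributions.

- The boundary term at $Y(\tau)$ is nonpositive by (4.4). The one at $y=0$ vanishes.
- The derivative of the weight contributes at most $-\frac{2M}7\mathcal E$, again by (4.4).
- The commutators and $\partial^i(\mathsf NR)$ are pointwise $O(|R|+|\partial R|+|\partial^2R|)$, because $R$ and $\partial R$ are bounded. The functions $\partial_\tau H$ and $\partial(HB)$ are bounded. These terms contribute at most $C_0\mathcal E$.
- The residual contributes at most $C_Me^{-\delta\tau}\mathcal E^{1/2}$.

The constant $C_0$ does not depend on $M$, since $W^{\rm app}$ is $C^3$-close to $\bar W(\Lambda\,\cdot)$ once $\tau_0$ is large. Fix $M$ with $2M/7\ge C_0+2$. This fixes the number $N$ of derivatives of the data that we use. Taking $\delta<\frac12$, we obtain
$$\mathcal E(\tau)^{1/2}\le e^{-(\tau-\tau_0)}\mathcal E(\tau_0)^{1/2}+C_Me^{-\delta\tau}.$$

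Choose $\tau_0$ so that the last term is at most $\frac14\eta_0^{1/2}$. By Step 1, the solution exists near $y=0$ at time $\tau_0$, and $\mathcal E(\tau_0)\le C(\tau_0)y_0^2$. Choose $y_0$ so that $\mathcal E(\tau_0)\le\eta_0/16$. This improves the bootstrap hypothesis.

By (H1), the solution exists for all $\tau\ge\tau_0$ and $y\le Y(\tau)$. After a finite time $Y(\tau)=Y$. Moreover $\hat W(\tau)\to\bar W(\Lambda\,\cdot)$ exponentially, both uniformly on $[0,Y]$ and in $H^2([Y/4,Y])$.

**Step 4: crossing $t=T$.** As $\ell\to0$, the coefficients of the system for $W^\ell$ converge to those of (3.2). By Step 3, $W^\ell(-1,\cdot)$ converges to $W^{\rm ss}(-1,\Lambda\,\cdot)$ in $H^2$ on the base of $\Delta$. By (H2), for all small $\ell$, the solution $W^\ell$ exists on $\Delta$ and is uniformly close to $W^{\rm ss}(\cdot,\Lambda\,\cdot)$.

Given a small $x>0$, take $\ell=(2x/Y)^{1/\lambda}$. Steps 1 and 3 cover the segment $[0,T-\ell]\times\{x\}$. The rescaled copy of $\Delta$ covers $[T-\ell,T+\ell]\times\{x\}$. This gives existence on $\mathcal D_1$ with $\delta_1=(2/Y)^{1/\lambda}$. Undoing the scaling gives (4.3).

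The profile depends continuously on $(\sigma_0,\mu_0,\Lambda)$. So the successive choices of $Y,\eta_0,M,\tau_0,y_0,x_1$ can all be made locally uniformly. ∎

### A light ray from the singularity

Since $\xi\le\ell^\kappa$, the bounds (4.3) give
$$|w|/A\lesssim\xi^{(\kappa-q-k)/\kappa},\qquad z+U^2\lesssim\ell^{\lambda+2q-2},\qquad |m|/r\lesssim\ell^{\lambda-q}.\tag{4.5}$$
All three exponents are positive. Radial null curves satisfy
$$\frac{dt}{d\xi}=\epsilon w\pm\sqrt\epsilon\,A .\tag{4.6}$$
Let $\epsilon=G=1$. For small $\xi$, the outgoing slope is positive by (4.5).

Consider the curve $t=T+\frac12\delta_1\xi^{1/\kappa}$. On it the outgoing slope is $O(\xi^{q/\kappa})$, while the curve's own slope is comparable to $\xi^{1/\kappa-1}$. Since $\kappa+q>1$, the curve is steeper on some interval $0<\xi\le\xi_2$. Outgoing rays cannot cross it there from below.

So the outgoing rays from the central points $(t_0,0)$, $t_0<T$, reach $\xi_2$ and stay below this curve. As $t_0\uparrow T$ they increase to a solution $t_H(\xi)$ of (4.6) with
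$$T\le t_H(\xi)\le T+\tfrac12\delta_1\xi^{1/\kappa}.$$
This is an outgoing null geodesic emanating from $(T,0)$. Together with Lemmas 1 and 3 and Proposition 4, it proves Theorem B. ∎

## 5. The global spacetime: proof of Theorem A

By (2.2), it suffices to solve (2.3) with data $(\nu,\sigma,\beta)$ and small parameters $\epsilon,G$.

**Step 1: the far region.** For $R\ge\frac12$, rescale by
$$\xi=R\tilde\xi,\qquad t=R^{3/2}\tilde t,\qquad (b,\mu,\omega)=(R^{-3/2}\tilde b,\ R^{-3}\tilde\mu,\ R^{-3/2}\tilde\omega),$$
leaving $a$ and $L$ unchanged. This preserves (2.3), with $\epsilon$ replaced by $\epsilon/R$ and $(\nu,\sigma,A_0)$ replaced by $(R^3\nu,R^3\sigma,A_0)(R^2\,\cdot)$.

For data in $\mathcal X$ and small $\epsilon$, the new data and coefficients are bounded on $\frac12\le\tilde\xi\le2$, with their derivatives, uniformly in $R$. The new $\sigma$ is bounded away from zero. The function $\nu$ enters only through $\nu$ and $x\nu'/\nu$, which are bounded. By (H1), the solution exists on $\{\xi\ge\frac12,\ 0\le t\le c_0\xi^{3/2}\}$, and there
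$$a\asymp A\asymp e^L\asymp1,\qquad |U|+|w|\lesssim\xi^{-1/2},\qquad z\lesssim\xi^{-1},\qquad |m|\lesssim1 .\tag{5.1}$$
The number $c_0>0$ and the constants depend only on bounds for $\varphi$ and the initial mass function on $\xi\ge\frac14$.

**Step 2: a Newtonian reference solution.** Let $\epsilon=G=0$. Regard $W^{\rm ss}$, with $\nu=\sigma=1$, as a solution $(n,z,U)(t,r)$ of the Euler equations. We have $r_\xi=A>0$ and $r(0,\xi)=a(0,1)\,\xi^{1+q/\kappa}$. So for some $t_*>0$ these fields are smooth, with $n,z>0$, on $\{|t|\le t_*,\ \frac14\le r\le2\}$.

For $0<T_*\le t_*$, the fields at time $-T_*$ define data (1.1), and hence a function $\varphi$, on $r\le2$. Multiply $\varphi$ by a fixed cutoff that equals $1$ for $r\le1$ and $0$ for $r\ge2$. This gives data $\varphi_*\in\mathcal X$ whose bounds on $\xi\ge\frac14$ do not depend on $T_*$.

By Step 1, the solution with these data exists for $\xi\ge\frac12$ and $0\le t\le t_1$, with $t_1\le t_*$ independent of $T_*$. After decreasing $t_1$, uniqueness shows that on $\frac12\le\xi\le\frac34$ it agrees with the self-similar solution, translated in time and relabelled by initial radius. Fix $T_*=t_1/2$, and use that self-similar solution for $\xi\le\frac34$. The variable $\omega$ is found by integration in $t$.

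We obtain a solution $W_*$ of (2.3) with data $\varphi_*$ that is smooth for $t<T_*$. For every $\xi_1>0$, it is also smooth on $\{\xi\ge\xi_1\}$ up to some time beyond $T_*$.

For these data $T=T_*$ and $\beta(0)=-q/T_*<0$. Relabelling divides $a^{\rm ss}$ by its initial value and changes $x$ by a diffeomorphism. Hence
$$\partial_x\log a(t,0)=(\alpha T_*^q)^{-2}\big((T_*-t)^{-\lambda}-T_*^{-\lambda}\big),$$
and so $\Lambda>0$.

**Step 3: perturbation.** Let $\mathcal O$ be a small $\|\cdot\|_N$-ball about $\varphi_*$, and let $\epsilon,G<\epsilon_0$. By Lemma 3, $\Lambda>0$ and $T$ is close to $T_*$. We cover three regions.

- Proposition 4 applies on $\xi\le\xi_1=\sqrt{x_1}$, with uniform constants.
- Step 1 gives the solution for $\xi\ge R_0$ and $t\le T_*+1+\xi$, if $R_0$ is large.
- For $\xi_1\le\xi\le R_0$, apply (H2) to $W_*$ twice. First use $0\le t\le T_*-\delta_*$ and a large domain that contains the centre. Then use $|t-T_*|\le\delta_*$ and a domain inside $\{\xi\ge\xi_1/2\}$. Here $\delta_*$ is chosen small after $\xi_1$, and then $\mathcal O$ and $\epsilon_0$ are shrunk.

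Let $\psi(\xi)=\xi^{1/\kappa}$ for $\xi\le1$ and $\psi(\xi)=\xi$ for $\xi\ge1$. We conclude that, for a uniform $\delta_2>0$, the solution is smooth on
$$\mathcal D=\{0\le t\le T+2\delta_2\psi(\xi)\}\setminus\{(T,0)\}.$$
By (4.3), (4.5), (5.1) and $\kappa+q>1$, there is a uniform $K$ such that
$$\begin{aligned}&|w|\le KA,\quad z+U^2+|m|/r+|m|\le K&&\text{on }\mathcal D,\\&K^{-1}\le a,A\le K,\quad n\le K\xi^{-6}&&\text{for }\xi\ge1,\\&A\le K\psi'(\xi)&&\text{on }t=T+\delta_2\psi(\xi).\end{aligned}\tag{5.2}$$

Now decrease $\epsilon_0$, keeping $K$ and $\delta_2$ fixed, so that
$$\sqrt\epsilon\,|w|\le A/2,\qquad 2K\sqrt\epsilon<\delta_2,\qquad 2\epsilon G|m|/r\le\tfrac12,$$
and so that $\epsilon z$ is small. This gives assertion 2. It also gives $\rho\ge p\ge0$ in physical units. At the centre the scalar curvature is $8\pi n$ in those units, so (4.3) gives assertion 3.

**Step 4: the Cauchy horizon.** Since $\sqrt\epsilon\,|w|\le A/2$, the gradient of $t$ is timelike. The two slopes in (4.6) have opposite signs, and their absolute values lie between $\frac12\sqrt\epsilon A$ and $\frac32\sqrt\epsilon A$. By (5.2), outgoing rays cannot cross $t=T+\delta_2\psi(\xi)$ from below.

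As in Section 4, the rays from $(t_0,0)$ increase, as $t_0\uparrow T$, to an outgoing ray $\mathcal H=\{t=t_H(\xi)\}$. It is now defined for all $\xi>0$, and $T\le t_H\le T+\delta_2\psi$. Set $t_H(0)=T$ and define
$$\mathcal M=\{(t,\mathbf y):\ 0\le t<t_H(|\mathbf y|)\}.$$
Away from its vertex, $\mathcal H$ lies in the interior of $\mathcal D$. This proves assertion 4.

**Step 5: global hyperbolicity and maximality.** Follow the outgoing ray through a point of $\mathcal M$ to the past. It reaches either the centre at a time $t_0<T$, or $\Sigma$ at a radius $\xi_0$. Set $u=t_0$ or $u=-\xi_0$ accordingly. The function $u$ is nondecreasing on future-directed causal curves. For $c<T$, the sets $\{u\le c,\ \xi\le R\}$ are compact in $\mathcal M$.

On a past-directed causal curve, $t$ stays in a bounded interval and $u$ does not increase. The coordinate $\xi$ is bounded, since $|d\xi/dt|$ is bounded for $\xi\ge1$. So the curve stays in a compact set. If it is past-inextendible, it must reach $\Sigma$, because $t$ is a time function. Hence $\Sigma$ is a Cauchy surface.

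Suppose $\mathcal M'\supsetneq\mathcal M$ is a smooth future extension with Cauchy surface $\Sigma$. Then some timelike curve from $\Sigma$ leaves $\mathcal M$ at a first point $Q$. The causal past $J^-(Q)$, taken down to $\Sigma$, is compact.

The fluid lines through the points of the curve before $Q$ meet $\Sigma$ inside this compact set. So $\xi$ is bounded on that part of the curve. If $\sup u<T$ there, that part lies in a compact subset of $\mathcal M$, and then $Q\in\mathcal M$. Hence $\sup u=T$. But then $J^-(Q)$ contains the whole central geodesic, on which the scalar curvature is unbounded. This contradicts compactness and proves assertion 1.

**Step 6: null infinity.** We now use physical units. Let $\mathcal C$ be the outgoing cone from $(0,0)$. Along it $r\to\infty$, the mass $m$ is bounded, and $\rho=O(r^{-6})$.

By Raychaudhuri's equation and $\rho+p\ge0$, the radius $r$ is concave along affinely parametrized radial null geodesics. Since $\Gamma>|U|$, we have $\mathbf e_+r>0>\mathbf e_-r$. So $\mathbf e_+r$ is bounded above on $\mathcal C$, and $\mathcal C$ is future complete. It also follows that, for some $c_1>0$,
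$$-\mathbf e_-r=\frac{1-2m/r}{2\,\mathbf e_+r}\ge c_1\qquad\text{on }\mathcal C .\tag{5.3}$$

An ingoing ray that leaves $\mathcal C$ at a time $t>t_H(1)$ meets $\mathcal H$ before it reaches $\xi=1$. Fix one such ray. On the region between $\mathcal C$ and $\mathcal H$ beyond this ray, choose double null coordinates $(u,v)$, increasing to the future, in which the ray is $v=v_0$. The Hessian identities in Lemma 1 give
$$\partial_v\log(-r_u)=\frac{2m/r^2-4\pi r(\rho-p)}{1-2m/r}\;r_v\ \le\ K\,\frac{r_v}{r^2}.$$
Integrating in $v$ gives $-r_u(u,v)\le K\,(-r_u(u,v_0))$. Integrating in $u$ then shows that the total decrease of $r$ along an ingoing ray, from $\mathcal C$ to $\mathcal H$, is bounded uniformly in $v$.

By (5.3) and concavity, $r$ decreases at rate at least $c_1$ in the affine parameter of the geodesic with initial velocity $\mathbf e_-$. These geodesics therefore leave $\mathcal M$ within uniformly bounded affine length. This proves assertion 5 and completes the proof of Theorem A. ∎
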